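\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{claim}{Claim}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\what}{\widehat}
\newcommand{\wti}{\widetilde}

\begin{document}
\title[Finite quotients of hyperbolic 3-manifold groups]{Ranks of finite quotients of hyperbolic 3-manifold groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
I.~Agol asked whether the fundamental group of a finite-volume hyperbolic 3-manifold has the same rank as its profinite completion. We show that the answer is no, and that every closed hyperbolic 3-manifold has finite covers which are counterexamples. For the proof we determine exactly when the group of a closed surface bundle with fiber of genus $g$ has a finite quotient of rank $2g+1$. We also construct closed hyperbolic 3-manifolds for which the difference between the two ranks grows linearly in cyclic covers.
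\end{abstract}

\keywords{3-manifolds, rank, profinite completion, virtual fibering}
\subjclass[2020]{57K32, 57M05, 57M10, 20E18}

\maketitle

\section{Introduction}

The \emph{rank} $\rk(\pi)$ of a finitely generated group $\pi$ is the least number of elements that generate it. The \emph{profinite rank} $\rk(\what{\pi})$ is the least number of elements that generate a dense subgroup of the profinite completion $\what\pi$. Equivalently,
\[ \rk(\what\pi)\,=\,\max\{\rk(Q)\mid Q \text{ is a finite quotient of }\pi\},\]
so that $\rk(\what\pi)\leq \rk(\pi)$. Among the questions at the end of his 2014 ICM address, I.~Agol \cite{Ag14} asked whether
\[ \rk(\what\pi)\,=\,\rk(\pi)\]
whenever $\pi$ is the fundamental group of a finite-volume hyperbolic 3-manifold. In other words, is the number of generators of such a group always certified by a finite quotient?

The evidence for a positive answer comes from fibered 3-manifolds. (All our 3-manifolds are compact, connected and orientable, and fibers are connected.) Given an epimorphism $\phi\colon\pi\to\Z$ we put
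\[ \pi_n\,=\,\phi^{-1}(n\Z).\]
We call $\phi\colon \pi_1(M)\to\Z$ \emph{fibered} if it is induced by a fibration $M\to S^1$. The following is the closed case of a result of M.~Boileau and S.~Friedl \cite[Proposition~2.2]{BF18}.

\begin{theorem}\label{thm:bf}
Let $\pi$ be the fundamental group of a closed 3-manifold and let $\phi\colon\pi\to\Z$ be fibered, with fiber of genus $g$. Then $\rk(\pi_n)\leq 2g+1$ for all $n$. For each prime $\ell$ there is an $n$ with
\[ \dim_{\F_\ell}H_1(\pi_n;\F_\ell)\,=\,\rk(\pi_n)\,=\,2g+1.\]
\end{theorem}

\begin{remark}\mbox{}
\begin{enumerate}
\item One chooses $n$ so that the $n$-th power of the monodromy acts trivially on the mod $\ell$ homology of the fiber. Since hyperbolic 3-manifolds are virtually fibered, each of them has a finite cover for which the two ranks agree. Agol points this out when he poses the question.
\item The two ranks differ for some other residually finite groups. G.~Noskov \cite{No83} showed that the difference is unbounded among metabelian groups, whereas by P.~Linnell and D.~Warhurst \cite{LW81} it is at most one for polycyclic groups. A.~Lucchini \cite{Lu01} showed that they can differ for free products of finite groups, see also \cite{KS91}. We know of no earlier example which is a hyperbolic 3-manifold group.
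\item The question is not the same as that of profinite rigidity, for which we refer to Y.~Liu \cite{Li23}. It asks for a specific formula for $\rk(\pi)$, and this formula can fail even if $\what\pi$ determines $\pi$.
\end{enumerate}
\end{remark}

Our first theorem answers Agol's question in the negative, and it does so in every commensurability class of closed hyperbolic 3-manifolds.

\begin{theorem}\label{mainthm}
Let $M$ be a closed hyperbolic 3-manifold. There exist a finite cover $\wti M$ of $M$ and a fibered class $\phi\colon \pi=\pi_1(\wti M)\to\Z$, with fiber of genus $g$ say, such that
\[ \rk(\pi_n)\,=\,2g+1\qquad\text{and}\qquad \rk(\what{\pi_n})\,\leq\, 2g\]
for all sufficiently large $n$ coprime to $6$.
\end{theorem}

The strategy is taken from \cite{BF18}: we pass to a fibered cover and read off ranks in the associated cyclic covers from the fiber and the action of the monodromy on its homology. The equality $\rk(\pi_n)=2g+1$ for large $n$ is a theorem of J.~Souto \cite{So08}. The new ingredient is the following converse to Theorem~\ref{thm:bf}. It says that, up to a sign, the mechanism of Theorem~\ref{thm:bf} is the only one by which a finite quotient can have rank $2g+1$.

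\begin{theorem}\label{mainthm-fib}
Let $M$ be a closed 3-manifold which fibers over $S^1$ with fiber $F$ of genus $g\geq 1$ and monodromy $f$. Then the following are equivalent:
\begin{enumerate}
\item some finite quotient of $\pi_1(M)$ has rank $2g+1$,
\item for some prime $\ell$ the map $f$ acts on $H_1(F;\F_\ell)$ as $\id$ or as $-\id$.
\end{enumerate}
\end{theorem}

Theorem~\ref{mainthm} only guarantees a difference of one between the two ranks. By working with classes that are not fibered we can make the difference arbitrarily large.

\begin{theorem}\label{mainthm2}
For every $k\geq 1$ there exist a closed hyperbolic 3-manifold $M$ and an epimorphism $\phi\colon\pi=\pi_1(M)\to\Z$ such that for all $n\geq 1$ we have
\[ (4k+2)n+1\,\leq\,\rk(\pi_n)\,\leq\,(4k+2)n+7
\quad\text{and}\quad
\rk(\what{\pi_n})\,\leq\,(3k+2)n+8.\]
\end{theorem}

In particular, the rank gradient $\liminf_n \frac1n\rk(\pi_n)$, which is studied in \cite{DFV14} and used in \cite{BF18}, can be strictly larger than its profinite analogue. Moreover, for every $c<\frac43$ there are closed hyperbolic 3-manifold groups $\pi$ with $\rk(\pi)>c\cdot\rk(\what\pi)$.

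\begin{remark}
Both upper bounds on the profinite rank use two published results on the generation of finite groups, which we state as Theorem~\ref{thm:monolithic}. These depend on the classification of finite simple groups.
\end{remark}

We prove Theorems~\ref{mainthm-fib} and \ref{mainthm} in Section~\ref{section:fibered} and Theorem~\ref{mainthm2} in Section~\ref{section:gradient}. Section~\ref{section:examples} contains examples of small rank and a conjecture.

\section{Finite quotients and fibered 3-manifolds}\label{section:fibered}

\subsection{Generators and complements}

This subsection contains a criterion for bounding the rank of a finite group. The argument goes back to W.~Gasch\"utz \cite{Ga55} and is standard in finite group theory, compare \cite{DL98}. We give it in the form that we need.

Let $Q$ be a finite group and $N$ a normal subgroup. A \emph{lift} of a tuple $(\bar q_1,\dots,\bar q_d)$ in $Q/N$ is a tuple $(q_1,\dots,q_d)$ in $Q$ that maps to it. There are $|N|^d$ lifts. A \emph{complement} of $N$ is a subgroup $H$ with $HN=Q$ and $H\cap N=1$.

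\begin{theorem}\label{thm:monolithic}
Let $L$ be a finite group with a unique minimal normal subgroup $N$, and suppose that $N$ is non-abelian.
\begin{enumerate}
\item We have $\rk(L)=\max\{2,\rk(L/N)\}$.
\item If $d\geq \rk(L)$, then at least half of the lifts of any generating $d$-tuple of $L/N$ generate $L$.
\end{enumerate}
\end{theorem}

Part (1) is due to A.~Lucchini and F.~Menegazzo \cite{LM97}. Part (2) is the main theorem of E.~Detomi and A.~Lucchini \cite{DL13}. They state it as the lower bound $\frac12$ for the probability that $d$ elements generate $L$, given that they generate $L$ modulo $N$. The two formulations agree, because the number of generating lifts does not depend on the generating tuple of $L/N$, see \cite{Ga55}.

\begin{proposition}\label{prop:criterion}
Let $Q$ be a finite group, let $N$ be a minimal normal subgroup with centralizer $C$, and let $d\geq\max\{2,\rk(Q/N)\}$. Suppose that one of the following holds:
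\begin{enumerate}
\item $N$ is abelian and has fewer than $|N|^d$ complements,
\item $N$ is non-abelian and has fewer than $\frac12|N|^d$ complements $H$ with $HC=Q$.
\end{enumerate}
Then $\rk(Q)\leq d$.
\end{proposition}

\begin{proof}
Fix a generating $d$-tuple of $Q/N$. Each of its lifts generates a subgroup $H$ with $HN=Q$, and each complement of $N$ contains exactly one lift.

If $N$ is abelian, then $H\cap N$ is normal in $HN=Q$. By minimality, either $H=Q$ or $H$ is a complement. Under assumption (1) there are more lifts than complements, so some lift generates $Q$.

Now let $N$ be non-abelian. Then $N\cap C=1$, so $N$ maps isomorphically onto a minimal normal subgroup $\bar N$ of $L=Q/C$. If $D\supset C$ is a normal subgroup of $Q$ whose image in $L$ meets $\bar N$ trivially, then $[D,N]\subset C\cap N=1$, and hence $D=C$. So $\bar N$ is the only minimal normal subgroup of $L$. The group $L/\bar N$ is a quotient of $Q/N$, and the lifts of our tuple to $Q$ correspond bijectively to the lifts to $L$ of its image in $L/\bar N$. By Theorem~\ref{thm:monolithic}, at least $\frac12|N|^d$ lifts generate a subgroup $H$ with $HC=Q$. For such an $H$ the subgroup $H\cap N$ is normalized by $H$ and centralized by $C$, so it is normal in $Q$. Again either $H=Q$ or $H$ is a complement, and assumption (2) shows that the first alternative occurs.
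\end{proof}

We will count complements by counting homomorphisms. Let $\rho\colon\pi\to Q$ be a homomorphism. We say that a homomorphism $\rho'\colon\pi\to Q$ is \emph{congruent to $\rho$ modulo $N$} if $\rho'(\gamma)N=\rho(\gamma)N$ for all $\gamma\in\pi$. Suppose that $\rho$ is onto and that $N\neq 1$. For a complement $H$ of $N$ we define
\[ \rho_H\colon\ \pi\xrightarrow{\ \rho\ }Q\longrightarrow Q/N\cong H\subset Q.\]
This homomorphism is congruent to $\rho$ modulo $N$ and has image $H$. Thus the $\rho_H$ are distinct from one another and from $\rho$, and we obtain the following lemma.

\begin{lemma}\label{lem:complements}
If $\rho\colon\pi\to Q$ is onto and $N\neq1$, then the number of complements of $N$ is strictly smaller than the number of homomorphisms congruent to $\rho$ modulo $N$.
\end{lemma}

\subsection{Proof of Theorem~\ref{mainthm-fib}}

We write $\Gamma=\pi_1(F)$ and $\pi=\pi_1(M)=\Gamma\rtimes\langle t\rangle$, where $t$ acts on $\Gamma$ by the monodromy. The group $\pi$ is generated by $2g+1$ elements.

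First suppose that (2) holds. If $f$ acts as $\id$, then $\pi$ maps onto $\F_\ell^{2g+1}$. Otherwise $\ell$ is odd and $\pi$ maps onto $\F_\ell^{2g}\rtimes\Z/2$, where $\Z/2$ acts by $-\id$. A generating set of this group with $d$ elements contains an involution $r\notin\F_\ell^{2g}$. After multiplying some of the other $d-1$ elements by $r$, we may assume that they all lie in $\F_\ell^{2g}$. They must then span this vector space, so $d\geq 2g+1$. This proves (1).

Now suppose that (2) fails. Let $\rho\colon\pi\to Q$ be an epimorphism onto a finite group. We show by induction on $|Q|$ that $\rk(Q)\leq 2g$. We may assume that $Q\neq 1$. Choose a minimal normal subgroup $N$ of $Q$. By induction $\rk(Q/N)\leq 2g$, so it is enough to verify one of the conditions of Proposition~\ref{prop:criterion} with $d=2g$.

\begin{claim}
If $N$ is abelian, then at most $|N|^{2g}$ homomorphisms are congruent to $\rho$ modulo $N$.
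\end{claim}

Here $N$ is an irreducible $\F_\ell[\pi]$-module for some prime $\ell$, and the homomorphisms in question are the maps $\gamma\mapsto u(\gamma)\rho(\gamma)$, where $u$ ranges over the group $Z^1(\pi;N)$ of cocycles. Since $\Gamma$ is normal, the subgroup $N^\Gamma$ of fixed vectors is a submodule. It is therefore $0$ or $N$.

Suppose that $N^\Gamma=0$. A cocycle that vanishes on the normal subgroup $\Gamma$ takes values in $N^\Gamma$. So a cocycle is determined by its values on the $2g$ generators of $\Gamma$, and $|Z^1(\pi;N)|\leq|N|^{2g}$.

Suppose that $N^\Gamma=N$. Then we can identify $N$ with a finite field $K$ of characteristic $\ell$, on which $t$ acts as multiplication by some $\theta\in K$. A cocycle $u$ is determined by $u(t)$ and by $u|_\Gamma$. The latter is a homomorphism with $u(t\gamma t^{-1})=\theta u(\gamma)$, so it lies in the $\theta$-eigenspace of $f^*$ on the $2g$-dimensional $K$-vector space $\Hom(\Gamma,K)=H^1(F;K)$. If this eigenspace were everything, then $\theta^2=1$, because $f$ preserves the intersection form, and (2) would hold. So the eigenspace has dimension at most $2g-1$, and $|Z^1(\pi;N)|\leq|K|\cdot|K|^{2g-1}$. The claim follows.

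By the claim and Lemma~\ref{lem:complements} we are done if $N$ is abelian. From now on let $N$ be non-abelian, with centralizer $C$. In particular $N$ is perfect and has trivial center.

\begin{claim}
A complement $H$ with $HC=Q$ is determined by the restriction of $\rho_H$ to $\Gamma$.
\end{claim}

Put $B=\rho_H(\Gamma)$. Since $H$ maps onto $L=Q/C$, the image of $B$ in $L$ is a normal subgroup with cyclic quotient. It is non-trivial because $L$ is not abelian. As we saw in the proof of Proposition~\ref{prop:criterion}, the image of $N$ is the only minimal normal subgroup of $L$. Hence $N\subset BC$. An element of $N$ that centralizes $B$ therefore centralizes $N$, and so it is trivial. Now if $H'$ is a complement such that $\rho_{H'}$ agrees with $\rho_H$ on $\Gamma$, then $\rho_H(t)^{-1}\rho_{H'}(t)$ lies in $N$ and centralizes $B$. Thus $\rho_{H'}=\rho_H$ and $H'=H$, as claimed.

It remains to show that fewer than $\frac12|N|^{2g}$ homomorphisms $\Gamma\to Q$ are congruent to $\rho|_\Gamma$ modulo $N$. We use the standard presentation of $\Gamma$. There are at most $|N|^{2g-2}$ choices for the images of the first $2g-2$ generators. The images $a,b$ of the last two generators then lie in prescribed cosets $a_0N$ and $b_0N$, and their commutator is prescribed. For a given $a$ this determines $ba^{-1}b^{-1}$, which leaves at most $|C_N(a)|$ choices for $b$. Here and below $C_N(a)$ denotes the centralizer of $a$ in $N$. Counting commuting pairs in two ways gives
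\[ \sum_{a\in a_0N}|C_N(a)|\,=\,\sum_{v\in N}|C_Q(v)\cap a_0N|\,\leq\,\sum_{v\in N}|C_N(v)|.\]
The group $N$ has trivial center and no subgroup of index two, so $|C_N(v)|\leq\frac13|N|$ for $v\neq1$. Since $|N|>4$, the last sum is at most
\[ |N|+\tfrac13|N|(|N|-1)\,<\,\tfrac12|N|^2.\]
This verifies condition (2) of Proposition~\ref{prop:criterion} and completes the proof of Theorem~\ref{mainthm-fib}.\qed

\subsection{Monodromies and roots of unity}

To apply Theorem~\ref{mainthm-fib} we need a monodromy that has infinitely many powers which are not congruent to $\pm\id$ modulo any prime. A suitable eigenvalue guarantees this.

\begin{lemma}\label{lem:twelve}
Let $A$ be a square integer matrix which has a primitive twelfth root of unity as an eigenvalue. If $n$ is coprime to $6$, then there is no prime $\ell$ with $A^n\equiv\pm\id \pmod \ell$.
\end{lemma}

\begin{proof}
The matrix $A^n$ also has a primitive twelfth root of unity as an eigenvalue. So its characteristic polynomial is divisible in $\Z[z]$ by $\Phi(z)=z^4-z^2+1$. If $A^n\equiv\pm\id$ modulo $\ell$, then $\Phi(z)\equiv(z\mp1)^4$ modulo $\ell$. This contradicts $\Phi(\pm1)=1$.
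\end{proof}

We will find such eigenvalues with the help of the following theorem of Agol \cite{Ag08,Ag13}, which builds on work of D.~Wise and of J.~Kahn and V.~Markovic.

\begin{theorem}\label{thm:vft}
Every closed hyperbolic 3-manifold has a finite cover that fibers over $S^1$, and a finite cover whose fundamental group maps onto a non-abelian free group.
\end{theorem}

Both properties pass to further finite covers, so one cover can be chosen to have both.

\begin{proposition}\label{prop:eigenvalue}
Every closed hyperbolic 3-manifold has a finite cover that fibers over $S^1$ in such a way that the action of the monodromy on the first homology of the fiber has a primitive twelfth root of unity as an eigenvalue.
\end{proposition}

\begin{proof}
By Theorem~\ref{thm:vft} there is a finite cover whose group $G$ admits a fibered class $\phi\colon G\to\Z$ and an epimorphism $q\colon G\to\Lambda$ onto a non-abelian free group. Put $\Gamma=\ker(\phi)$. Then $q(\Gamma)$ is a finitely generated normal subgroup of $\Lambda$. It is non-trivial since $\Lambda/q(\Gamma)$ is cyclic, and so it has finite index. We replace $\Lambda$ by $q(\Gamma)$ and $G$ by the preimage of $q(\Gamma)$, and we rescale $\phi$ so that it is onto. After this change $q(\Gamma)=\Lambda$.

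Choose an epimorphism $\varepsilon\colon\Lambda\to\Z/12$ and a primitive twelfth root of unity $\zeta$. Let $V$ be the module $\C$ on which $\lambda\in\Lambda$ acts by $\zeta^{\varepsilon(\lambda)}$. An Euler characteristic count gives
\[\dim H^1(\Lambda;V)\,=\,\rk(\Lambda)-1\,>\,0.\]
We consider the finite-index subgroup
\[ \pi\,=\,\{\gamma\in G\mid \varepsilon(q(\gamma))\equiv\phi(\gamma)\pmod{12}\}.\]
Since $\varepsilon(q(\Gamma))=\Z/12$, we have $\phi(\pi)=\Z$. So $\phi|_\pi$ is a fibered class of the corresponding cover, with fiber group $\Gamma'=\Gamma\cap\pi$. An element $\gamma\in\pi$ acts on $V$ by $\zeta^{\phi(\gamma)}$.

The inflation map $H^1(\Lambda;V)\to H^1(G;V)$ is injective because $q$ is onto. The restriction map $H^1(G;V)\to H^1(\pi;V)$ is injective by the transfer. So there is a cocycle $u\colon\pi\to V$ that is not a coboundary. If $u$ vanished on $\Gamma'$, then it would come from $H^1(\Z;V)$, which is zero since $\zeta\neq1$. Therefore $u|_{\Gamma'}$ is a non-zero homomorphism $\Gamma'\to\C$. For $t\in\pi$ with $\phi(t)=1$ and $\gamma\in\Gamma'$ it satisfies $u(t\gamma t^{-1})=\zeta u(\gamma)$. Thus $\zeta$ is an eigenvalue of the monodromy.
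\end{proof}

\subsection{Proof of Theorem~\ref{mainthm}}

The last ingredient is Souto's theorem \cite[Theorem~1.1]{So08}.

\begin{theorem}\label{thm:souto}
Let $f$ be a pseudo-Anosov homeomorphism of a closed orientable surface of genus $g\geq2$. For all sufficiently large $n$ the fundamental group of the mapping torus of $f^n$ has rank $2g+1$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{mainthm}]
Let $\wti M$ be the fibered cover given by Proposition~\ref{prop:eigenvalue}. We denote by $\phi$ its fibered class, by $f$ the monodromy and by $g$ the genus of the fiber. Since $\wti M$ is hyperbolic, we have $g\geq2$ and we can take $f$ to be pseudo-Anosov. The group $\pi_n$ is the fundamental group of the mapping torus of $f^n$. By Theorem~\ref{thm:souto} it has rank $2g+1$ for all large $n$. If $n$ is coprime to $6$, then by Lemma~\ref{lem:twelve} the monodromy $f^n$ violates condition (2) of Theorem~\ref{mainthm-fib}. So every finite quotient of $\pi_n$ has rank at most $2g$.
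\end{proof}

\section{Finite quotients and the rank gradient}\label{section:gradient}

The manifolds of Theorem~\ref{mainthm2} will be circular chains of blocks. Each block contributes two new generators and two equations that they satisfy. We will see that each block adds two to the rank, but on average only about $\frac32$ to our bound on the profinite rank. We assign different primes to different blocks. The idea of exploiting coprimality in this way is borrowed from the work on free products of finite groups in \cite{KS91,Lu01}.

\subsection{Equations in finite groups}

In this subsection $Q$ is a finite group, $N$ is a normal subgroup and $p$ is a prime. We write $|N|_p$ for the largest power of $p$ that divides $|N|$.

\begin{lemma}\label{lem:roots}
Let $x\in Q$ and put $X=\{x'\in xN\mid (x')^p=x^p\}$. Then
\[ \sum_{x'\in X}|C_N(x')|\,\leq\,|N|\cdot|N|_p.\]
\end{lemma}

\begin{proof}
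An orbit of the conjugation action of $N$ contributes at most $|N|$ to the sum. So it suffices to show that $X$ meets at most $|N|_p$ orbits.

Put $w=x^p$ and $Z=C_N(w)$. All elements of $X$ commute with $w$, so $X\subset xZ$, and $x$ normalizes $Z$. We write each $x'\in X$ as the product of its $p$-part $x'_p$ and its part of order prime to $p$. The second factor generates the same cyclic group as its $p$-th power, which is the prime-to-$p$ part of $w$. Since $p$-th roots in this cyclic group are unique, the second factor is the same element $c$ for all $x'\in X$. It is a power of $w$, so it commutes with $Z$. Consequently $x'=x'_pc$ with $x'_p\in x_pZ$.

Let $U$ be a Sylow $p$-subgroup of $\langle x_p\rangle Z$ that contains $x_p$. We have $\langle x_p\rangle Z=UZ$, so by Sylow's theorem $x'_p$ is conjugate into $U$ by an element of $Z$. Conjugation by $Z$ fixes $c$ and preserves the coset $x_pZ$. Hence every element of $X$ is conjugate under $N$ to an element of the set $(U\cap x_pZ)c$. This set has $|U\cap Z|\leq|N|_p$ elements.
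\end{proof}

\begin{proposition}\label{prop:count}
Let $x_0,y_0,z,z'\in Q$. The number of pairs $(x,y)\in x_0N\times y_0N$ with
\[ y^2x^{-p}=z\qquad\text{and}\qquad xyxy^{-1}=z'\]
is at most $|N|^{3/2}\,|N|_p^{1/2}$.
\end{proposition}

\begin{proof}
Let $S$ be the set of these pairs. For $x\in x_0N$ let $\delta(x)$ be the number of $y$ with $(x,y)\in S$. Given $x$, the second equation determines $yxy^{-1}$, so $\delta(x)\leq|C_N(x)|$. Given $y$, the first equation determines $x^p$. By Lemma~\ref{lem:roots} we obtain
\[ \sum_{x\in x_0N}\delta(x)^2\,=\,\sum_{(x,y)\in S}\delta(x)\,\leq\,\sum_{y\in y_0N}\ \sum_{x\,:\,(x,y)\in S}|C_N(x)|\,\leq\,|N|^2\,|N|_p.\]
The Cauchy--Schwarz inequality now gives
\[ |S|^2\,=\,\Big(\sum_{x\in x_0N}\delta(x)\Big)^2\,\leq\,|N|\sum_{x\in x_0N}\delta(x)^2\,\leq\,|N|^3\,|N|_p.\qedhere\]
\end{proof}

\subsection{The blocks}

Let $p$ be an odd prime. In the free group on $x$ and $y$ we consider the words
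\[ a\,=\,y^2x^{-p}\qquad\text{and}\qquad b\,=\,xyxy^{-1}.\]
They are the relators of a genus two Heegaard diagram of a prism manifold. The next lemma records what we need about this diagram. We use the convention $[u,v]=uvu^{-1}v^{-1}$.

\begin{lemma}\label{lem:handlebody}
There exist a handlebody $H$ whose fundamental group is free on $x,y$, and a decomposition $\partial H=P_-\cup P_+$ into two pairs of pants with common boundary, such that the following hold:
\begin{enumerate}
\item $P_-$ and $P_+$ are $\pi_1$-injective in $H$,
\item $\pi_1(P_-)=\langle a,b\rangle$,
\item $\pi_1(P_+)$ lies in the normal closure of $a$ and $b$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider a Klein bottle with an open disk removed. Its fundamental group is free on an orientation-preserving loop $x$ and an orientation-reversing loop $y$, and its boundary is $b$. Let $H$ be the orientable $I$-bundle over this surface. It is a handlebody of genus two. Its boundary is the union of a vertical annulus and the orientation double cover $T$, which is a torus with two holes.

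The subgroup $\pi_1(T)$ of $\pi_1(H)$ has the free basis $x,\,y^2,\,yxy^{-1}$, and therefore also the free basis $a,\,x,\,b$. The two boundary curves of $T$ represent $b$ and $yby^{-1}$. We have $[a,x]=[y^2,x]$, and so
\[ x\,(yby^{-1})\,x^{-1}\,=\,xyxy^{-1}\cdot y^2xy^{-2}x^{-1}\,=\,b\,[a,x].\]
Thus, in the basis $a,x,b$, the boundary curves of $T$ represent the conjugacy classes of $b$ and $b[a,x]$, exactly as they do for the standard generators of a torus with two holes. By the Dehn--Nielsen--Baer theorem \cite[Theorem~8.8]{FM12} we can identify $T$ with this standard model.

In the standard model, $a$ and $ba$ are represented by disjoint simple closed curves that cut $T$ into two pairs of pants. Their groups are $\langle b,a\rangle$ and $\langle ba,xa^{-1}x^{-1}\rangle$. Each of the two contains one component of $\partial T$. We obtain $P_-$ and $P_+$ by adding to each of them the adjacent half of the vertical annulus.
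\end{proof}

Let $T_0$ be a torus with one hole. We define $W_p$ to be the orientable 3-manifold obtained from $H$ by attaching three copies of $T_0\times I$. We glue the three annuli $\partial T_0\times I$ to regular neighborhoods in $\partial H$ of the three curves $P_-\cap P_+$. The boundary of $W_p$ consists of two surfaces $R_-$ and $R_+$ of genus three, where $R_\pm$ is the union of a copy of $P_\pm$ and three copies of $T_0$.

\begin{proposition}\label{prop:block}
The manifold $W=W_p$ has the following properties.
\begin{enumerate}
\item The group $\pi_1(W)$ is generated by $\pi_1(R_-)$, $x$ and $y$, and the elements $y^2x^{-p}$ and $xyxy^{-1}$ lie in $\pi_1(R_-)$.
\item There is an epimorphism from $\pi_1(W)$ onto the dihedral group $D_p$ of order $2p$ that is trivial on $\pi_1(R_-)$ and on $\pi_1(R_+)$.
\item $W$ is irreducible, it has incompressible boundary, it contains no incompressible torus, and it is not an $I$-bundle.
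\item There are essential simple closed curves $\gamma_\pm\subset R_\pm$ such that every boundary curve of an essential annulus in $W$ can be isotoped off $\gamma_-\cup\gamma_+$.
\end{enumerate}
\end{proposition}

\begin{proof}
For either sign we can view $W$ as the result of gluing $H$ to $R_\pm\times I$ along $P_\pm$. Hence
\[ \pi_1(W)\,=\,\pi_1(R_\pm)*_{\pi_1(P_\pm)}\pi_1(H).\]
This proves (1) and shows that $R_-$ and $R_+$ are incompressible.

For (2) we send $x$ to a rotation of order $p$ and $y$ to a reflection. This kills $a$ and $b$, so it extends to an epimorphism on $\pi_1(W)$ that is trivial on $\pi_1(R_-)$. Each of the three copies of $T_0$ in $R_+$ is attached to $P_+$ along a single circle. So $\pi_1(R_+)$ is generated by $\pi_1(P_+)$ and the groups of these three subsurfaces. The former is killed by Lemma~\ref{lem:handlebody}~(3). The latter are killed because they are conjugate into $\pi_1(R_-)$.

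We turn to (3). The manifold $W$ is a union of handlebodies along incompressible annuli, so it is irreducible. Suppose that it contains an incompressible torus, and isotope the torus to meet the three annuli minimally. Then it meets them in essential circles. An incompressible annulus in $T_0\times I$ with boundary in $\partial T_0\times I$ is parallel into $\partial T_0\times I$. By minimality the torus is therefore disjoint from the three annuli. So it lies in a handlebody, which is impossible. An $I$-bundle with two boundary components of genus three is a product, and $W$ is not a product by (2).

For (4) we use the characteristic submanifold of $W$, into which every essential annulus can be isotoped \cite{JS79,Jo79}. It meets $R_\pm$ in an essential subsurface. If this subsurface were all of $R_\pm$, then $W$ would be an $I$-bundle. So we can take $\gamma_\pm$ to be a boundary curve of the subsurface, or any essential curve if the subsurface is empty.
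\end{proof}

\subsection{Proof of Theorem~\ref{mainthm2}}

We put $s=2k+1$ and choose distinct odd primes $p_1,\dots,p_s$. For each $i\in\Z/s$ we glue the boundary component $R_+$ of $W_{p_i}$ to the boundary component $R_-$ of $W_{p_{i+1}}$. We use an orientation-reversing homeomorphism for which the image of $\gamma_+$ and the curve $\gamma_-$ together fill the surface. (Any given gluing map has this property after composition with a high power of a pseudo-Anosov map.) Let $M$ be the resulting closed 3-manifold. Let $\phi\colon\pi=\pi_1(M)\to\Z$ be the epimorphism dual to one of the gluing surfaces.

\begin{claim}
The manifold $M$ is hyperbolic.
\end{claim}

By Proposition~\ref{prop:block}~(3), $M$ is irreducible and the gluing surfaces are incompressible, so $M$ is Haken. Suppose that $M$ contains an incompressible torus, and isotope it to meet the gluing surfaces minimally. It does not lie in a single block, so it is cut into essential annuli. By Proposition~\ref{prop:block}~(4), a curve of intersection can be isotoped off each of the two curves $\gamma_+$ and $\gamma_-$ on its gluing surface. This is impossible since these curves fill. Furthermore $M$ is not Seifert fibered, since otherwise the gluing surfaces would be horizontal and the blocks would be $I$-bundles. The claim now follows from Thurston's hyperbolization theorem for Haken manifolds \cite{Th82}.

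The cover of $M$ corresponding to $\pi_n$ is a circular chain of $m=sn$ blocks. We denote their primes by $q_1,\dots,q_m$, in order. Each of $p_1,\dots,p_s$ occurs exactly $n$ times in this list.

We first bound the rank from below. The group $\pi_n$ is the fundamental group of a circular graph of groups, whose vertex groups are the groups of the blocks. The epimorphisms of Proposition~\ref{prop:block}~(2) are trivial on all edge groups. So they combine to give an epimorphism
\[ \pi_n\longrightarrow \Z*D_{q_1}*\dots*D_{q_m}.\]
Each dihedral factor has rank two. By Grushko's theorem
\[\rk(\pi_n)\,\geq\,2m+1\,=\,(4k+2)n+1.\]

Next we cut the chain open along the bottom surface of the first block. Let $\Gamma_0\subset\pi_n$ be the group of this surface, and let $\Gamma_i\subset\pi_n$ be the group of the union of the first $i$ blocks of the resulting linear chain. Then $\Gamma_0$ is generated by six elements, and $\pi_n$ is generated by $\Gamma_m$ and one further element $t$. By Proposition~\ref{prop:block}~(1) there are elements $x_i,y_i$ with
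\begin{equation}\label{eq:chain}
\Gamma_i=\langle\Gamma_{i-1},x_i,y_i\rangle,\qquad y_i^2x_i^{-q_i}\in\Gamma_{i-1},\qquad x_iy_ix_iy_i^{-1}\in\Gamma_{i-1}.
\end{equation}
In particular $\rk(\pi_n)\leq 2m+7=(4k+2)n+7$.

Finally let $d=(3k+2)n+8$, and let $\rho\colon\pi_n\to Q$ be an epimorphism onto a finite group. We show by induction on $|Q|$ that $\rk(Q)\leq d$. We may assume that $Q\neq1$. Let $N$ be a minimal normal subgroup of $Q$, so that $\rk(Q/N)\leq d$ by induction. We count the homomorphisms $\rho'$ that are congruent to $\rho$ modulo $N$.

There are at most $|N|^6$ possibilities for the restriction of $\rho'$ to $\Gamma_0$, and at most $|N|$ for $\rho'(t)$. Once the restriction to $\Gamma_{i-1}$ is fixed, \eqref{eq:chain} shows that $\rho'(x_i)$ and $\rho'(y_i)$ solve a fixed system of equations as in Proposition~\ref{prop:count}. So there are at most $|N|^{3/2}|N|_{q_i}^{1/2}$ possibilities for the restriction to $\Gamma_i$. Since the primes $p_1,\dots,p_s$ are distinct, we have $|N|_{p_1}\cdots|N|_{p_s}\leq|N|$. The number of homomorphisms $\rho'$ is therefore at most
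\[ |N|^7\,\prod_{i=1}^m|N|^{3/2}\,|N|_{q_i}^{1/2}\,\leq\,|N|^{7+\frac32sn+\frac12n}\,=\,|N|^{d-1}\,\leq\,\tfrac12|N|^d.\]
By Lemma~\ref{lem:complements}, $N$ has fewer than $\frac12|N|^d$ complements. Proposition~\ref{prop:criterion} gives $\rk(Q)\leq d$, which completes the proof of Theorem~\ref{mainthm2}.\qed

\section{Examples}\label{section:examples}

The proof of Theorem~\ref{mainthm} gives no control over the genus of the fiber. If we are free to choose the manifold, then every genus $g\geq2$ occurs.

\begin{proposition}\label{prop:examples}
For every $g\geq2$ there is a closed hyperbolic 3-manifold whose fundamental group has rank $2g+1$, while all of its finite quotients are generated by $2g$ elements.
\end{proposition}

\begin{proof}
Let $B\in\operatorname{SL}(2,\Z)$ have order six. On the orthogonal sum $\Z^2\oplus\Z^2$ of two symplectic planes, the map $(u,v)\mapsto(Bv,u)$ is symplectic. Its characteristic polynomial is $\det(z^2-B)=z^4-z^2+1$. Let $A\in\operatorname{Sp}(2g,\Z)$ be the direct sum of this map and the identity on $\Z^{2g-4}$. By a theorem of A.~Papadopoulos \cite{Pa82}, every element of $\operatorname{Sp}(2g,\Z)$ is induced by a pseudo-Anosov homeomorphism of the closed surface of genus $g$. Choose such a homeomorphism $f$ for $A$.

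The mapping torus of $f^n$ is hyperbolic by Thurston's theorem \cite{Th82}. If $n$ is large and coprime to $6$, then it has the required properties by Theorem~\ref{thm:souto}, Lemma~\ref{lem:twelve} and Theorem~\ref{mainthm-fib}.
\end{proof}

For $g=2$ these manifolds have first homology group $\Z$, their groups have rank five, and all finite quotients have rank at most four. In the same family the two ranks agree whenever $n$ is divisible by $6$, since $A^6=-\id$. So both answers to Agol's question occur infinitely often among the cyclic covers of a single manifold.

Theorem~\ref{mainthm2} shows that the difference of the two ranks is unbounded, but it only gives ratios approaching $\frac43$. We expect that more is true.

\begin{conjecture}
The ratio $\rk(\pi)/\rk(\what\pi)$ is unbounded as $\pi$ ranges over the fundamental groups of closed hyperbolic 3-manifolds.
\end{conjecture}

\end{document}
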